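\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\la{\lambda}
\def\La{\Lambda}
\def\ga{\gamma}
\def\ka{\kappa}
\def\de{\delta}
\def\ve{\varepsilon}
\def\vt{\vartheta}
\def\om{\omega}
\def\pa{\partial}
\def\one{\mathbf 1}
\def\supp{\operatorname{supp}}
\def\pf{\noindent{\bf Proof. }}
\def\QED{\hfill Q.E.D.\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Lattice points in smooth domains]{Sharp estimates for the lattice
point discrepancy of smooth domains with degenerate boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the error in the lattice point count for the dilates $\la D$ of
an arbitrary bounded domain $D\subset\RR^n$ with smooth boundary. Let
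$1+\ga$ be the decay rate of the Fourier transform of the indicator function
of $D$. We prove that the error is $O(\la^{n-1-\min\{\ga,77/208\}+\ve})$. For
$\ga\le77/208$ the exponent is attained for a residual set of positions of
$D$. In $\RR^3$ the worst exponent is therefore exactly $2-1/h$ whenever the
height $h$ of the boundary is at least $208/77$. The threshold comes from
Huxley's bound for plane arcs, and would become $1/2$ under the conjectured
planar bound.

We also show that almost every rotation of an arbitrary smooth domain
satisfies the Landau--Hlawka bound $O(\la^{n-2+2/(n+1)})$, with the power
savings obtained by Huxley and W.~M\"uller for positively curved convex
bodies. Neither result assumes convexity, analyticity or finite type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $D\subset\RR^n$, $n\ge2$, be a bounded domain with $C^\infty$ boundary
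$S$. Its lattice point discrepancy is
$$
\Delta_D(\la,t):=\#\big(\ZZ^n\cap(\la D+t)\big)-\la^n|D|,
\qquad \la\ge2,\ t\in\RR^n,
$$
and we put $\Delta_D^*(\la):=\sup_t|\Delta_D(\la,t)|$. Counting the unit cubes
which meet the boundary gives $\Delta^*_D(\la)=O(\la^{n-1})$.

If $D$ is convex and $S$ has positive Gaussian curvature, the classical work
of Landau, van der Corput, Hlawka \cite{Hl} and Herz \cite{He} gives the bound
\begin{equation}\label{landau}
O(\la^{n-2+\frac2{n+1}}).
\end{equation}
For such bodies M.~N.~Huxley \cite{Hu} ($n=2$) and W.~M\"uller \cite{Mu}
($n\ge3$) lowered the exponent to $a_n+\ve$, where
\begin{equation}\label{an}
a_2=\tfrac{131}{208},\quad a_3=\tfrac{63}{43},\quad a_4=\tfrac{40}{17},\quad
a_n=n-2+\tfrac{n+4}{n^2+n+2}\quad(n\ge5).
\end{equation}
A further small improvement for $n\ge3$ is due to J.~Guo \cite{G1}.

When the curvature vanishes, \eqref{landau} may fail, as B.~Randol \cite{R1}
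showed for the bodies $x_1^{2k}+\dots+x_n^{2k}<1$. Plane domains of finite
type are well understood through the work of Randol, Y.~Colin de Verdi\`ere
\cite{CdV}, and W.~M\"uller and W.~G.~Nowak \cite{MN}. If the maximal order of
contact with a tangent line is $k\ge3$, the discrepancy is $O(\la^{1-1/k})$,
and this is sharp.

In higher dimensions, sharp results have been confined to special classes;
see the survey \cite{IKKN}. The work closest to ours is that of A.~Iosevich,
E.~Sawyer and A.~Seeger \cite{ISS}. For convex bodies of finite line type they
isolated the contribution of the points where all principal curvatures vanish,
with an error depending on the dimension and the multitype. Convex bodies with
isolated flat points are studied in \cite{Pe} and \cite{BCGGT}.

\medskip
To discuss general domains, let $\ga=\ga(D)\ge0$ be the supremum of all
$\beta\ge0$ for which
\begin{equation}\label{decay}
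|\widehat{\one_D}(\xi)|\le C_\beta(1+|\xi|)^{-1-\beta},\qquad\xi\in\RR^n.
\end{equation}
This is also the uniform decay rate of the Fourier transforms of smooth
measures on $S$. Smoothing and Poisson summation lead to
\begin{equation}\label{old}
\Delta_D^*(\la)=O(\la^{n-1-\frac{\ga}{n-\ga}+\ve}).
\end{equation}
To my knowledge, nothing better has been available for general domains, even
with analytic boundary; compare M.~Greenblatt \cite{Gr}. On the other hand, a
single term of the Poisson series is $O(\la^{n-1-\ga+\ve})$. The problem is to
decide where the truth lies between these exponents. We shall reduce it to the
lattice point problem for non-degenerate plane arcs. Put
$$\psi(y):=y-\lceil y\rceil+\tfrac12 .$$

\begin{defn}\label{planar}
A number $\ka\in[1/2,1]$ is a {\rm planar exponent} if there is an $N\geq3$
with the following property. Whenever $C,M\ge1$, $I$ is an interval of length
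at most $M$, and the real function $G\in C^N(I)$ satisfies
$$
C^{-1}\le M|G''|\le C,\qquad |G^{(k)}|\le CM^{1-k}\quad(3\le k\le N),
$$
we have $|\sum_{m\in I\cap\ZZ}\psi(G(m))|\le C'M^\ka$, with $C'$ depending only
on $C$ and $\ka$.
\end{defn}

By van der Corput's theorem \cite{Kr}, $2/3$ is a planar exponent. By Huxley's
estimates for rounding error sums \cite{Hu}, so is every
$\ka\in(131/208,1]$. One expects every $\ka\in(1/2,1]$ to be one. Our main
result is the following.

\begin{thm}\label{main}
Let $D\subset\RR^n$ be a bounded domain with smooth boundary, and let $\ka$ be
a planar exponent. Then for every $\ve>0$, uniformly in $\rho\in SO(n)$,
$$
\Delta^*_{\rho D}(\la)\le C_\ve\,\la^\ve\big(\la^{n-1-\ga(D)}+\la^{n-2+\ka}\big).
$$
\end{thm}

The first term cannot be lowered, even if no supremum over translations is
taken. Let $\alpha(D)$ be the infimum of all $a$ with
$\Delta_D(\la,0)=O(\la^a)$.

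\begin{thm}\label{sharp}
For every bounded domain $D$ with smooth boundary, the Euclidean motions $g$
with $\alpha(gD)\ge n-1-\ga(D)$ form a residual subset of
$SO(n)\ltimes\RR^n$.
\end{thm}

Together with Huxley's exponent, these two theorems give

\begin{cor}\label{exact}
If $\ga(D)\le77/208$, then
$$\max_g\alpha(gD)=n-1-\ga(D),$$
and the maximum is attained on a residual set of motions. If every
$\ka\in(1/2,1]$ is a planar exponent, the same holds whenever $\ga(D)\le1/2$.
\end{cor}

The threshold does not depend on the dimension. Van der Corput's exponent
alone gives the corollary for $\ga(D)\le1/3$.

In $\RR^3$, the work of I.~A.~Ikromov, M.~Kempe and D.~M\"uller \cite{IKM}
(see also \cite{IM}) computes $\ga(D)$ from Newton polyhedra. Suppose that $S$
is of finite type, that is, no tangent plane has contact of infinite order.
Write $S$ near $x\in S$ as a graph over its tangent plane, let $h(x,S)$ be
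Varchenko's height of the graphing function, and put $h(S):=\max_xh(x,S)$.

\begin{cor}\label{three}
If $D\subset\RR^3$ has smooth boundary $S$ of finite type and
$h(S)\ge208/77$, then $\max_g\alpha(gD)=2-1/h(S)$.
\end{cor}

For $h(S)=4$, for instance, the exact exponent is $7/4$, while \eqref{old}
gives $21/11$. Decay rates for a class of hypersurfaces in $\RR^4$ are
determined in \cite{IT}.

We do not determine the exponent when $\ga(D)>77/208$. For special bodies,
such as Randol's, the second term in Theorem \ref{main} can be replaced by a
smaller one. In general, however, the remaining range contains a form of the
circle problem.

\begin{prop}\label{circle}
Suppose that $\Delta_D^*(\la)=O(\la^{1+\ka})$ for every smooth convex
$D\subset\RR^3$ with $\ga(D)\ge1/2$. Then the discrepancy of a disc of integer
radius $\la$ is $O(\la^\ka)$, uniformly in the centre.
\end{prop}

\medskip
The positions in Theorem \ref{sharp} are typical in the sense of category. A
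second classical question is whether \eqref{landau} is restored for positions
which are typical in the sense of measure. Results of this kind go back to
Randol \cite{R2} for analytic convex bodies, and to Colin de Verdi\`ere
\cite{CdV} for plane domains of finite type. A.~N.~Varchenko \cite{V} treated
arbitrary smooth domains in the mean over rotations, for each fixed $\la$; this
does not control all $\la$ for a fixed rotation. Guo \cite{G2} obtained
\eqref{landau}, with a small power saving, for almost all rotations of a convex
body of finite type. The next theorem answers the question for all smooth
domains.

\begin{thm}\label{ae}
Let $D\subset\RR^n$ be a bounded domain with smooth boundary, and let $a_n$ be
given by \eqref{an}. For almost every $\rho\in SO(n)$ and every $\ve>0$,
$$\Delta^*_{\rho D}(\la)=O(\la^{a_n+\ve}).$$
\end{thm}

This too comes from a reduction to the non-degenerate case. By Theorem
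\ref{transfer} below, any exponent $a>n-2$ which is valid uniformly for pieces
of hypersurfaces with non-vanishing curvature is valid, up to $\ve$, for almost
every rotation of every smooth domain.

\subsection{Outline of the proofs and plan of the article}

The strategy is taken from the treatment of maximal averages in \cite{IKM}.
There the surface is cut into pieces on which the curvature has a definite
size. Most pieces are sliced into plane curves, to which a planar theorem is
applied with explicit dependence on the small curvature. Oscillatory integrals
in several variables are needed only on the remaining, most degenerate part.
The resulting condition $p>\max\{h,2\}$ combines an oscillation index with a
planar threshold, and so does Theorem \ref{main}.

The decomposition in \cite{IKM} uses Puiseux series and is tied to two
variables. We use instead the level sets of the norm of the Hessian, after a
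local approximation by polynomials in the manner of Y.~Yomdin \cite{YC}. (For
other decompositions by the size of derivatives, see \cite{Gr}, \cite{Oh}.)
Where the Hessian has size $\eta$, slicing shows that $\psi$ may be mollified
at scale $\eta$ at the cost of the planar error. After this, the $j$th harmonic
of $\psi$ survives only where the Hessian is $O(1/j)$. There the gradient is
constant up to $O(1/j)$ on each of boundedly many pieces. Hence only $O(1)$
terms of the Poisson series matter for each $j$, in place of the $j^{n-1}$ terms
which lead to \eqref{old}.

Section \ref{prelim} collects facts on polynomials. The planar estimate is
proved in Section \ref{strips}, the flat part is treated in Section \ref{flat},
and the two are combined in Section \ref{proofmain}.

For Theorem \ref{ae} we rescale the pieces anisotropically, as is also done in
\cite{IKM}. Section \ref{caps} divides the boundary into caps which become
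non-degenerate after an affine change of variables, or else are flat at the
relevant scale. The rescaling distorts the lattice, and Section \ref{rot} shows
that the distortion is harmless on average. The estimate for non-degenerate
pieces is supplied in Section \ref{nondeg}. Section \ref{rest} contains the
proofs of the other statements made above.

\section{Auxiliary statements on polynomials}\label{prelim}

We write $d:=n-1$, $e(y):=e^{2\pi iy}$ and $Q:=[-1,1]^d$. All polynomials have
bounded degree. Implicit constants may depend on this bound, on $n$, and on the
constants in the hypotheses. A set or map is called {\it tame} if it is
semialgebraic of bounded complexity. We use the following standard facts
\cite{vdD}, \cite{YC}.

A tame subset of $\RR$ is a union of $O(1)$ points and intervals. A tame
function of one variable is $C^1$ and monotone on each of $O(1)$ open intervals
which cover its domain up to $O(1)$ points. A tame map has a tame section over
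its image. The $s$-neighborhood of the boundary of a tame subset of $Q$ has
measure $O(s)$ for $0<s\le1$.

For a real polynomial $P$ on $\RR^d$ with Hessian matrix $P''$, put
\begin{equation}\label{Z}
Z_\eta:=\{x\in Q:|P''(x)|\le\eta\},
\end{equation}
where the Hilbert--Schmidt norm is used. The first lemma is a case of Yomdin's
quantitative Sard theorem.

\begin{lemma}\label{sard}
The set $\nabla P(Z_\eta)$ is covered by $O(1)$ balls of radius $O(\eta)$.
\end{lemma}

\pf Let $g=\pa_iP$, and let $c:g(Z_\eta)\to Z_\eta$ be a tame section of $g$.
Its coordinates are bounded and piecewise monotone, so $\int|c'|\lesssim1$.
Differentiating $g(c(s))=s$ gives $1\le\eta|c'(s)|$. Thus $g(Z_\eta)$ consists
of $O(1)$ points and intervals of length $O(\eta)$. \QED

\begin{lemma}\label{zeros}
Let $\Pi\ne0$ be a polynomial on $\RR^d$, and let $w_0(x)\in[0,\infty]$ be the
distance from $x$ to the complex zero set of $\Pi$.
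\begin{enumerate}
\item[(a)] If $\Pi_1$ divides $\Pi$ and $|y-x|\le w_0(x)/2$, then
$|\Pi_1(y)|\sim|\Pi_1(x)|$.
\item[(b)] In any fixed ball, the set $\{w_0\le s\}$ has measure $O(s)$.
\end{enumerate}
\end{lemma}

\pf For (a), factor the restriction of $\Pi_1$ to the line through $x$ and $y$.

If $w_0(x)\le s$, Taylor's formula gives
$|\Pi(x)|\le\sum_{\alpha\ne0}s^{|\alpha|}|\pa^\alpha\Pi(x)|$. For a large
constant $K$, the positive maximum of the numbers
$(Ks)^{|\alpha|}|\pa^\alpha\Pi(x)|$ is therefore attained at some $\alpha\ne0$.
So there are an index $i$ and a derivative $p$ of $\Pi$, possibly of order
zero, with $|p(x)|\le Ks|\pa_ip(x)|\ne0$. Then $x_i$ lies within $O(s)$ of a
complex root of $p$, regarded as a polynomial in $x_i$. Fubini's theorem gives
(b). \QED

\section{Uniform estimates for thin strips along plane curves}\label{strips}

Let $\ka$ be a planar exponent. If $f''$ is very small, the sum
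$\sum\psi(f(x))$ may show no cancellation at all. We prove that it nevertheless
changes little under a small vertical shift. The device of counting by rows
near a rational tangent is familiar from the planar theory \cite{Kr},
\cite{MN}.

\begin{prop}\label{strip}
Let $f$ be a real polynomial with $|f''|\sim1/R$ on an interval $I$ of length
$L\lesssim R$. Then, for $|u|\lesssim1$,
$$
\Big|\sum_{x\in I\cap\ZZ}\big(\psi(f(x)+u)-\psi(f(x))\big)\Big|
\lesssim(1+L)^\ka\log(2+L)+(|u|R)^{1/2}.
$$
\end{prop}

\pf We may assume that $u>0$. After cutting $I$ into $O(1)$ equal parts, we may
assume that $L/R$ is small, and also that $L\ge1$. Markov's inequality gives
$|f^{(k)}|\lesssim R^{-1}L^{2-k}$ on $I$ for $k\ge2$. Up to $O(1)$, our sum
equals $|T|-\#(T\cap\ZZ^2)$, where
$$T:=\{(x,y):x\in I,\ f(x)\le y<f(x)+u\}.$$

\medskip
{\bf Step 1. A change of lattice basis.} Let $q_0:=c(R/L)^{1/2}\ge1$ with a
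small constant $c$. By Dirichlet's theorem there are coprime integers $a,q$
with $1\le q\le q_0$ such that $p(x):=qf'(x)-a$ satisfies
$$|p(x)|\le1/q_0+Cq_0L/R\lesssim(L/R)^{1/2}\quad\mbox{on }I.$$
Choose integers $a',q'$ with $a'q-aq'=1$ and $|q'|\le q/2$. Then
$|q'p|\le3/4$ if $c$ is small. The substitution
$$X=a'x-q'y,\qquad Y=qy-ax$$
preserves $\ZZ^2$ and area. Along the graph of $f$ we have $dY/dx=p$ and
$dX/dx=(1-q'p)/q\sim1/q$. So this graph becomes a curve $\mathcal C$ given by
$Y=g(X)$, where
$$g'=\frac{qp}{1-q'p},\qquad g''=\frac{q^3f''}{(1-q'p)^3}.$$
Put $L_1:=L/q$ and $R_1:=R/q^3$. Then $X$ ranges over an interval of length
$\sim L_1$, and
\begin{equation}\label{g}
|g'|\lesssim(L_1/R_1)^{1/2}\lesssim1,\qquad|g''|\sim R_1^{-1},\qquad
|g^{(k)}|\lesssim R_1^{-1}L_1^{2-k}\quad(k\ge2).
\end{equation}
For the last bound, note that the $k$th derivative of $q'p$ is $O(L^{-k})$.
In the new coordinates $T=\bigcup_{0\le\theta<1}(\mathcal C+\theta v)$, where
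$v=u(-q',q)$. We have
$$|v|\lesssim qu\lesssim(uR)^{1/2},\qquad |v|R_1\lesssim uR.$$

\medskip
{\bf Step 2. Counting by rows.} Let $\ell(Y)$ be the measure of the horizontal
section of $T$ at height $Y$. This section lies in the $|v|$-neighborhood of
$\{X:|g(X)-Y|\le|v|\}$, a union of at most two intervals. By \eqref{g},
$$\ell(Y)\lesssim|v|+(|v|R_1)^{1/2}\lesssim(uR)^{1/2}.$$
As $\ell$ is tame, it follows that
$\sum_{Y\in\ZZ}\ell(Y)=|T|+O((uR)^{1/2})$.

Each section consists of $O(1)$ intervals. The number of integers in an
interval, minus its length, is a sum of terms $\pm\psi(\pm X)$ over its two
endpoints $X$. The signs depend only on whether the endpoint is a left or a
right one, and on whether it is included.

Discard the $O(1+|v|)$ rows which meet one of the two end segments of $T$, or
are tangent to $\mathcal C$ or $\mathcal C+v$. In the other rows the endpoints
are exactly the intersections with these two curves, and the signs are constant
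along each of their monotone arcs. It therefore suffices to show that
\begin{equation}\label{rows}
\Big|\sum_Y\psi(\pm G(Y))\Big|\lesssim L^\ka\log(2+L)
\end{equation}
when $X=G(Y)$ is a monotone arc of a translate of $\mathcal C$.

\medskip
{\bf Step 3. Dyadic decomposition of the slope.} The part of the arc where
$|g'|\le R_1^{-1/2}$ meets $O(1)$ rows. By \eqref{g}, the rest splits into
$O(\log(2+L))$ arcs on each of which $|g'|\sim s$ for some $s\lesssim1$. Put
$$M_s:=R_1s^3,\qquad Y_s:=s\min\{L_1,sR_1\}.$$
On such an arc, $Y$ ranges over an interval of length $O(Y_s)$. From
$G''=-g''/(g')^3$, $d/dY=(g')^{-1}d/dX$ and \eqref{g} we get
$$|G''|\sim M_s^{-1},\qquad|G^{(k)}|\lesssim M_s^{-1}Y_s^{2-k}\quad(k\ge2).$$
Moreover, again by \eqref{g},
$$Y_s/M_s=\min\{L_1/(R_1s^2),\,1/s\}\gtrsim1.$$
If $M_s\ge1$, Definition \ref{planar} thus applies on each of $O(Y_s/M_s)$
intervals of length at most $M_s$. If $M_s<1$, we use the trivial bound
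$O(1+Y_s)$. In both cases the arc contributes $O(1+Y_sM_s^{\ka-1})$. Finally,
since $\ka\ge1/2$,
$$
Y_sM_s^{\ka-1}\le sL_1^\ka(sR_1)^{1-\ka}(R_1s^3)^{\ka-1}
=L_1^\ka s^{2\ka-1}\lesssim L^\ka.
$$
This proves \eqref{rows}. \QED

\section{Estimation of exponential sums near the flat points}\label{flat}

In this section and in Proposition \ref{poly} we make the following
assumptions. The real polynomial $P$ has bounded coefficients. The function $b$
is supported in a cube of side $\de$ inside $Q$, where
$\la^{-1/2}\le\de\le1$, and $|\pa^\alpha b|\lesssim_\alpha\de^{-|\alpha|}$. In
particular, $b$ has bounded variation on every line. Finally,
\begin{equation}\label{A}
\Big|\int b(x)e(\tau P(x)-\xi\cdot x)\,dx\Big|\le A
\qquad\mbox{for }\la\le|\tau|\le\la^2,\ \xi\in\RR^d.
\end{equation}
We denote by $\mathcal L$ an arbitrary translate of $\la^{-1}\ZZ^d$.

Let $\mathcal V$ be the set of the vectors $e_i$ and $e_i+e_k$, $i\ne k$. By
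polarization, $Q$ has a partition into tame sets $Q_v$, $v\in\mathcal V$, such
that
\begin{equation}\label{dir}
|\pa_v^2P|\sim|P''|\quad\mbox{on }Q_v.
\end{equation}

\begin{lemma}\label{expsum}
If $\eta\ge\la^{-1/2}$ and $1\le|j|\le1/\eta$, then
$$
\Big|\sum_{x\in\mathcal L\cap Z_\eta}b(x)e(j\la P(x))\Big|
\lesssim\la^d\big(A+(|j|\eta\la)^{-1/2}\big).
$$
\end{lemma}

\pf A line in direction $v$ meets $Q_v\setminus Z_\eta$ in $O(1)$ intervals, on
which $|\pa^2_vP|\gtrsim\eta$. We apply van der Corput's lemma on these
intervals and subtract the result from \eqref{A}. This gives, for all $\xi$,
\begin{equation}\label{intZ}
\Big|\int_{Z_\eta}b(x)e(j\la P(x)-\xi\cdot x)\,dx\Big|
\lesssim A+(|j|\eta\la)^{-1/2}.
\end{equation}

Let $\om$ be the convolution of $\one_{Z_\eta}$ with a compactly supported
mollifier at scale $\la^{-1/2}$. It differs from $\one_{Z_\eta}$ only within
distance $\la^{-1/2}$ of the boundary of $Z_\eta$. Replacing $\one_{Z_\eta}$ by
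$\om$ therefore changes the sum by $O(\la^{d-1/2})$ and the integral
\eqref{intZ} by $O(\la^{-1/2})$. Both errors are acceptable, since
$|j|\eta\le1$. By Poisson summation, the modified sum is at most
$$
\la^d\sum_{m\in\ZZ^d}\Big|\int b(x)\om(x)\,e\big(\la(jP(x)-m\cdot x)\big)\,dx\Big|.
$$
By Lemma \ref{sard} and the bound $|j|\le\la^{1/2}$, the set
$K:=j\nabla P(\supp\om)$ is covered by $O(1)$ balls of radius $O(1)$. For the
$O(1)$ points $m$ within distance $1$ of $K$ we use \eqref{intZ}.

If $m$ has distance $s\ge1$ from $K$, substitute $x=\la^{-1/2}z$. The amplitude
then has bounded derivatives. The phase has gradient at least $\la^{1/2}s$, and
its derivatives of order two and higher are $O(\la^{1/2})$. Integration by parts
bounds the integral by $O((\la^{1/2}s)^{-d-1})$. These terms add up to
$O(\la^{-1})$. \QED

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{The case of a polynomial graph}

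\begin{prop}\label{poly}
Under the assumptions of Section \ref{flat}, uniformly in $c\in\RR$,
$$
\Big|\sum_{x\in\mathcal L}b(x)\psi(\la P(x)+c)\Big|
\lesssim\la^d(A+\la^{\ka-1})\log^2\la.
$$
\end{prop}

\pf Write $F:=\la P+c$. Let $\eta$ run through the numbers $2^i\eta_0$ from
$\eta_0:=\la^{-1/2}$ up to a value $\eta_1\sim1$, chosen so that $\eta_1\ge2$
and $Z_{\eta_1}=Q$. Put
$$
E_{\eta_0}:=Z_{\eta_0},\qquad E_\eta:=Z_\eta\setminus Z_{\eta/2}\quad(\eta>\eta_0).
$$
Fix an even Schwartz function $k$ such that $\hat k=1$ on $[-1/2,1/2]$ and
$\supp\hat k\subset[-1,1]$. Let
$$
\psi_\eta(y):=\int\psi(y-\eta s)k(s)\,ds=\sum_{j\ne0}c_j\hat k(j\eta)e(jy),
\qquad|c_j|=\frac1{2\pi|j|}.
$$
On $E_\eta$ we split $\psi=(\psi-\psi_\eta)+\psi_\eta$.

\medskip
{\bf Step 1. The term $\psi-\psi_\eta$ for $\eta>\eta_0$.} Fix
$v\in\mathcal V$. The set $\mathcal L\cap Q$ lies on $O(\la^{d-1})$ progressions
$x_0+\la^{-1}\ZZ v$. The corresponding lines meet $E_\eta\cap Q_v$ in $O(1)$
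intervals. On these, by \eqref{dir}, the polynomial $f(s):=F(x_0+sv/\la)$
satisfies the hypotheses of Proposition \ref{strip} with $R=\la/\eta$ and
$L\lesssim\la$. If $|u|\le\eta$, then $(|u|R)^{1/2}\le\la^{1/2}\le\la^\ka$.
Removing $b$ by partial summation, we obtain
$$
\Big|\sum_{\mathcal L\cap E_\eta}b\,\big(\psi(F+u)-\psi(F)\big)\Big|
\lesssim\la^{d-1+\ka}\log\la,\qquad|u|\le\eta.
$$
This is uniform in $c$. By telescoping, it holds for all $u$ with an additional
factor $1+|u|/\eta$. We put $u=-\eta s$, integrate against $k(s)\,ds$ and sum
over $\eta$. The total contribution is $O(\la^{d-1+\ka}\log^2\la)$.

\medskip
{\bf Step 2. The term $\psi-\psi_{\eta_0}$.} Convolution with $k$ reproduces
affine functions, so
$$|\psi(y)-\psi_{\eta_0}(y)|\lesssim\sum_{l\in\ZZ}(1+|y-l|/\eta_0)^{-2}.$$
The sum $W$ of the Fej\'er kernel $(\sin\pi y/\pi y)^2$ and its translate by
$1/2$ satisfies $W(y)\gtrsim(1+|y|)^{-2}$, and $\supp\widehat W\subset[-1,1]$.
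Hence $|\psi-\psi_{\eta_0}|$ is majorized by a trigonometric polynomial of
degree at most $1/\eta_0$ with coefficients $O(\eta_0)$.

For $b\ge0$, Lemma \ref{expsum} now bounds the contribution by
$$
\la^d\eta_0\Big(1+\sum_{1\le j\le1/\eta_0}\big(A+(j\eta_0\la)^{-1/2}\big)\Big)
\lesssim\la^d(A+\la^{-1/2}).
$$
This is the only place where the sign of $b$ matters. All weights to which we
apply the proposition are non-negative, and {\it we include $b\ge0$ among the
assumptions of Section \ref{flat}.}

\medskip
{\bf Step 3. The terms $\psi_\eta$.} For $j\ne0$ we have $\hat k(j\eta_1)=0$,
and summation by parts gives
$$
\sum_\eta\hat k(j\eta)\one_{E_\eta}
=\sum_{\eta<\eta_1}\big(\hat k(j\eta)-\hat k(2j\eta)\big)\one_{Z_\eta}.
$$
On the right only the $O(1)$ values of $\eta$ with $1/4\le|j|\eta\le1$ occur,
and there are none if $|j|>\la^{1/2}$. By Lemma \ref{expsum},
$$
\Big|\sum_\eta\sum_{\mathcal L\cap E_\eta}b\,\psi_\eta(F)\Big|
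\lesssim\sum_{1\le j\le\la^{1/2}}\frac{\la^d}j(A+\la^{-1/2})
\lesssim\la^d(A+\la^{-1/2})\log\la.
$$
The three steps together prove the proposition. \QED

\subsection{Reduction of the smooth case to polynomial graphs}\label{reduce}

Fix $\beta\ge0$ for which \eqref{decay} holds. Take a finite smooth partition of
unity near $\overline D$ by non-negative functions $\chi$ with small supports.
If $\supp\chi\subset D$, then $\chi$ contributes $O(1)$ to the discrepancy, by
Poisson summation.

Suppose that $\supp\chi$ meets $S$, and rotate $D$ and $\chi$ by $\rho$. After a
permutation and sign change of the coordinates, the domain is given near
$\supp\chi$ by $x_n<\phi(x')$. All derivatives of $\phi$ are bounded uniformly
in $\rho$, and we suppress $\rho$ from now on. For $g\in C_0^\infty(\RR)$,
Euler's summation formula gives
$$
\sum_{l<y}g(l)=\int_{-\infty}^yg-\psi(y)g(y)+O(\|g''\|_{L^1}).
$$
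We apply it on each of the $O(\la^d)$ relevant vertical lattice lines, with
error $O(1/\la)$, and add up the integrals by Poisson summation. The
contribution of $\chi$ to $\Delta_D(\la,t)$ is then
\begin{equation}\label{psisum}
-\sum_{x\in\mathcal L}b_0(x)\psi(\la\phi(x)+t_n)+O(\la^{n-2}),
\end{equation}
where $b_0(x):=\chi(x,\phi(x))$ and $\mathcal L=\la^{-1}(\ZZ^d-t')$.

The measure $b_0\,dx$ on the graph of $\phi$ is the distribution
$-\chi\,\pa_n\one_D$. So \eqref{decay} implies
\begin{equation}\label{b0}
\Big|\int b_0(x)e(\tau\phi(x)-\xi\cdot x)\,dx\Big|\lesssim|\tau|^{-\beta}.
\end{equation}
Let $0<\ve<1/2$ and $\de:=\la^{-\ve}$. Multiplying $b_0$ by a smooth partition
of unity at scale $\de$, we split it into $O(\de^{-d})$ functions $b\ge0$. Each
of them satisfies \eqref{b0}, since the integral is convolved in $\xi$ with a
kernel of bounded $L^1$-norm.

Translate the support of $b$ to the origin, and let $P$ be the Taylor polynomial
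of $\phi$ of degree $\lceil3/\ve\rceil$. Then $|\phi-P|\lesssim\la^{-3}$ on
$\supp b$, so \eqref{A} holds with $A\lesssim\la^{-\beta}+\la^{-1}$. As
$y-\psi(y)$ is non-decreasing, we have
$$
\psi(y'+s)-2s\le\psi(y)\le\psi(y'-s)+2s\qquad\mbox{if }|y-y'|\le s.
$$
We use this with $s=C\la^{-2}$. Up to $O(\la^{d-2})$, the sum of
$b\,\psi(\la\phi+t_n)$ then lies between two sums covered by Proposition
\ref{poly}. Altogether,
$$
\Delta_D^*(\la)\lesssim_\ve\la^{d\ve}\,(\la^{n-1-\beta}+\la^{n-2+\ka})\log^2\la .
$$
Since $\ve$ is arbitrary and $\beta$ can be taken arbitrarily close to $\ga(D)$,
Theorem \ref{main} follows. \QED

\section{Decomposition of a polynomial graph into caps}\label{caps}

We turn to Theorem \ref{ae}. Let $B$ be the unit ball of $\RR^d$.

\begin{prop}\label{cap}
Let $P$ be a real polynomial with bounded coefficients and
$\det P''\not\equiv0$. Let $\La\ge2$ and $\La^{-1}\le\de\le1$. There are
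ellipsoids $U_i=x_i+T_iB$ of diameter $O(\de)$, numbers $r_i$ with
$\La^{-1}\le r_i\lesssim\de$, and functions $\om_i\in C_0^\infty(U_i)$ with
$\sum\om_i=1$ on $Q$, such that the following hold.
\begin{enumerate}
\item[(i)] For every $N$, the functions $\om_i(x_i+T_iz)$ and
$$P_i(z):=r_i^{-2}\big(P(x_i+T_iz)-P(x_i)-\nabla P(x_i)\cdot T_iz\big)$$
are uniformly bounded in $C^N(B)$.
\item[(ii)] For each $i$, either $r_i\lesssim\La^{-1}$, or
$|\det P_i''|\gtrsim1$ on $B$.
\item[(iii)] The number of indices is $O(\de^{-1}\La^{n-2}\log\La)$, and
$$\sum_i(|U_i|r_i^2)^{\frac{n-2}n}\lesssim\de^{-1}\log\La.$$
\end{enumerate}
\end{prop}

\pf Write $H:=P''$, and let $\Pi_k$ be the sum of the squares of the $k\times k$
minors of $H$. It does not depend on the choice of orthonormal basis. If the
eigenvalues of $H$ are ordered so that $|\mu_1|\ge\dots\ge|\mu_d|$, then
$\Pi_k^{1/2}\sim|\mu_1\cdots\mu_k|$. Let $w_0$ be associated to
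$\Pi_1\cdots\Pi_d$ as in Lemma \ref{zeros}, and define
$$
w:=\min\{\de,w_0\}+\La^{-1},\qquad\vt:=(\La w)^{-2},\qquad
r^2:=w^2(|\mu_d|+\vt).
$$
Then $w$ is $1$-Lipschitz, and $\La^{-1}\le r\lesssim\de$ on bounded sets.
Consider the quadratic forms
$$g_x(v):=r(x)^{-2}\big\langle(H(x)^2+\vt(x)^2)^{1/2}v,v\big\rangle .$$
The longest semi-axis of the ellipsoid $\{g_x\le1\}$ is $\sim w(x)$, and the
others are $\gtrsim r(x)$.

\medskip
{\bf Claim.} {\it For $x$ in a fixed ball and a small constant $c$, the
inequality $g_x(y-x)\le c$ implies $w(y)\sim w(x)$, $r(y)\sim r(x)$ and
$g_y\sim g_x$.}

\medskip
Let $w,\vt,r$ now denote the values at $x$. For small $c$ we have
$|y-x|\le w/8$, so $w(y)\sim w$ and $\vt(y)\sim\vt$. If $w<4/\La$, then
$\vt\sim1$ and $r(y)\sim r\sim\La^{-1}$, and both forms are comparable to
$\La^2|v|^2$.

Assume that $w\ge4/\La$, so that $w_0(x)\ge3w/4$. By Lemma \ref{zeros}(a), each
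$\Pi_k$, and hence each $|\mu_k|$, is positive and constant up to bounded
factors on the ball of radius $3w/8$ about $x$. In particular $r(y)\sim r$.

Fix any $y$ with $|y-x|\le w/8$, and work in an orthonormal eigenbasis of
$H(y)$. Each $k\times k$ minor of $H$ is a polynomial which is
$O(|\mu_1\cdots\mu_k|)$ on the ball of radius $w/4$ about $y$. Its gradient at
$y$ is therefore $O(|\mu_1\cdots\mu_k|/w)$. For the leading principal minors
this says that $\sum_{l\le k}\nabla H_{ll}/\mu_l=O(1/w)$. For $j>k$, the minor
with rows $1,\dots,k$ and columns $1,\dots,k-1,j$ has gradient
$\mu_1\cdots\mu_{k-1}\nabla H_{kj}$. Thus
$$|\nabla H_{kj}(y)|\lesssim|\mu_k|/w\qquad(j\ge k).$$
Put $m_k:=(\mu_k^2+\vt^2)^{1/2}$. For $i\le k\le j$ we have
$|\mu_k|\le(m_im_k)^{1/2}$ and $1/w\lesssim m_j^{1/2}/r$. By the symmetry of
third derivatives, it follows that for all $i,k,j$
\begin{equation}\label{third}
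|\pa_i\pa_k\pa_jP(y)|\lesssim r^{-1}(m_im_km_j)^{1/2}.
\end{equation}

We conclude as in the theory of self-concordant functions \cite{NN}. Let
$K:=(H^2+\vt^2)^{1/2}$, with $\vt$ held fixed. Differentiating $K^2=H^2+\vt^2$
at $y$ gives
$$(m_k+m_j)\,\pa_iK_{kj}=(\mu_k+\mu_j)\,\pa_iH_{kj},$$
so $|\pa_iK_{kj}|\le|\pa_iH_{kj}|$. By \eqref{third},
\begin{equation}\label{self}
|\langle(\pa_vK)u,u\rangle|\lesssim r^{-1}\langle Kv,v\rangle^{1/2}\langle Ku,u\rangle
\end{equation}
throughout the ball of radius $w/8$ about $x$. If $g_x(v)\le c$, the function
$a(s):=r^{-2}\langle K(x+sv)v,v\rangle$ satisfies $a(0)\le c$ and
$|a'|\lesssim a^{3/2}$. Hence $a\le2c$ on $[0,1]$ if $c$ is small. By
\eqref{self}, $\log\langle K(x+sv)u,u\rangle$ then has bounded derivative in $s$
for every $u\ne0$. This proves the claim.

\medskip
The metric $g$ is thus slowly varying. The covering construction of
\cite[\S1.4]{Ho} yields points $x_i\in Q$, boundedly overlapping ellipsoids
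$U_i=\{y:g_{x_i}(y-x_i)<c\}$, and a partition of unity $\om_i$ on $Q$ with the
bounds in (i); here $c$ may have to be decreased. We put
$$r_i:=r(x_i),\qquad T_i:=c^{1/2}r_i\,(H(x_i)^2+\vt(x_i)^2)^{-1/4}.$$
Since $\pm H\le K$, the claim shows that $P_i''$ is bounded on $B$. As $P_i$ is
a polynomial vanishing to second order at $0$, this gives (i).

If $\La r_i$ exceeds a large constant, then $w\ge4/\La$ and $|\mu_d|\ge\vt$ at
$x_i$. In that case $|\det P_i''(0)|\sim1$, and Lemma \ref{zeros}(a) gives (ii).

Finally, let $w_i:=w(x_i)\lesssim1$. Then $|U_i|\gtrsim w_ir_i^{n-2}$, and hence
$$
1\lesssim\La^{n-2}\frac{|U_i|}{w_i},\qquad
(|U_i|r_i^2)^{\frac{n-2}n}=|U_i|\Big(\frac{r_i^{n-2}}{|U_i|}\Big)^{\frac2n}
\lesssim\frac{|U_i|}{w_i}.
$$
By bounded overlap, $\sum|U_i|/w_i$ is at most a constant times the integral of
$1/w$ over a fixed ball. By Lemma \ref{zeros}(b), this integral is
$O(\de^{-1}+\log\La)$, and (iii) follows. \QED

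\section{Estimation of the discrepancy for almost every rotation}\label{rot}

For a lattice $\Gamma\subset\RR^n$ and a bounded function $f$ with compact
support, put
$$
E_\la(f,\Gamma):=\sup_t\Big|\sum_{z\in\Gamma+t}f(z/\la)
-\frac{\la^n}{\operatorname{covol}\Gamma}\int f\Big|.
$$
Then $\Delta^*_{\rho D}(\la)=E_\la(\one_D,\rho^{-1}\ZZ^n)$.

Given $C$ and $N$, a {\it bump} is a function $\chi$ supported in
$\{|x|\le C\}$ with $\|\chi\|_{C^N}\le C$. A {\it patch} is a function
$\chi\one_{\{F<0\}}$, where $\chi$ is a bump and $F$ has $C^N$-norm at most $C$
on the unit neighborhood of $\supp\chi$. We require that on $\supp\chi$ both
$|\nabla F|$ and the absolute value of the Gaussian curvature of the level sets
of $F$ be at least $1/C$. We call $a$ {\it admissible} if, for some $N$ and
every $C$,
$$E_\la(f,\ZZ^n)\lesssim\la^a\qquad(\la\ge1)$$
uniformly over all patches $f$.

\begin{thm}\label{transfer}
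Let $a>n-2$ be admissible, and let $D\subset\RR^n$ be a bounded domain with
smooth boundary. Then $\Delta^*_{\rho D}(\la)=O(\la^{a+\ve})$ for almost every
$\rho\in SO(n)$ and every $\ve>0$.
\end{thm}

\subsection{A single cap}

Let $d\rho$ be normalized Haar measure. For $\La\ge2$ define, as an upper
integral,
$$\mathcal E(f):=\int_{SO(n)}\sup_{\La\le\la\le2\La}E_\la(f,\rho\ZZ^n)\,d\rho .$$
Control of a discrepancy through short vectors of distorted dual lattices
appears in M.~M.~Skriganov's work on polyhedra \cite{Sk}. We need only a first
moment bound.

\begin{lemma}\label{one}
Let $\Phi$ be an affine map of $\RR^n$ whose linear part $T$ satisfies
$\|T\|+\|T^{-1}\|\lesssim\La^2$, and let $N$ be large. Then
$\mathcal E(f\circ\Phi^{-1})\lesssim1$ if $f$ is a bump. If $f$ is a patch and
$a>0$ is admissible, then
$$\mathcal E(f\circ\Phi^{-1})\lesssim\La^a|\det T|^{a/n}+\log\La.$$
\end{lemma}

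\pf Let $V$ be an ellipsoid centred at the origin. The proportion $p(s)$ of the
sphere of radius $s$ which lies in $V$ is non-increasing in $s$. Also
$\#\{m\in\ZZ^n:0<|m|\le s\}\lesssim s^n$ for all $s>0$. Hence
\begin{equation}\label{siegel}
\int\#(\rho\ZZ^n\cap V\setminus\{0\})\,d\rho=\sum_{m\ne0}p(|m|)
\lesssim\int p(|x|)\,dx=|V|.
\end{equation}
Put $\la_1:=\la|\det T|^{1/n}$ and $\Gamma:=|\det T|^{1/n}T^{-1}\rho\ZZ^n$. This
lattice has covolume $1$, and
$E_\la(f\circ\Phi^{-1},\rho\ZZ^n)=E_{\la_1}(f,\Gamma)$. Its dual $\Gamma^*$ is
the image of $\rho\ZZ^n$ under a fixed volume preserving linear map. By
\eqref{siegel}, the mean number of non-zero vectors of $\Gamma^*$ of length at
most $s$ is $O(s^n)$.

For a bump, Poisson summation gives
$$
E_{\la_1}(f,\Gamma)\lesssim\la_1^n\sum_{m\in\Gamma^*\setminus\{0\}}(1+\la_1|m|)^{-n-1}.
$$
The right side varies by a bounded factor for $\La\le\la\le2\La$, and its mean
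is $O(1)$.

For a patch, let $\ell$ be the length of the shortest non-zero vector of
$\Gamma^*$. Then $\La^{-4}\lesssim\ell\lesssim1$, and the set of $\rho$ with
$\ell\le s$ has measure $O(s^n)$. By reduction theory and Mahler's transference
theorem \cite{Ca}, $\Gamma$ has a basis $v_1,\dots,v_n$ with $\prod|v_i|\sim1$
and $|v_i|\lesssim1/\ell$. Take integer multiples of these vectors of length
$\sim1/\ell$. They span a sublattice $\ell^{-1}J\ZZ^n$ of index
$\sim\ell^{-n}$, where $\|J\|+\|J^{-1}\|\lesssim1$.

The function $f\circ J$ is again a patch, with a larger constant $C$. We apply
admissibility to each coset of the sublattice, or the trivial bound if
$\la_1\ell<1$. This gives
$$E_{\la_1}(f,\Gamma)\lesssim\ell^{-n}+\la_1^a\,\ell^{a-n}.$$
The mean of $\ell^{-n}$ is $O(\log\La)$, and that of $\ell^{a-n}$ is $O(1)$.
\QED

\subsection{Proof of Theorem \ref{transfer}}

Let $0<\ve<1$, let $\La$ be large, and put $\de:=\La^{-\ve}$. Take a partition of
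unity near $\overline D$ by $O(\de^{-n})$ functions $\chi\ge0$, each a bump
rescaled to a ball of radius $\de$. If $\supp\chi\subset D$, then
$\mathcal E(\chi)\lesssim1$ by Lemma \ref{one}.

Suppose that $\supp\chi$ meets $S$. As $\mathcal E$ is invariant under Euclidean
motions, we may assume that $\chi$ is supported within $O(\de)$ of $0\in S$, and
that $D$ is given there by $x_n<\phi(x')$. A Taylor polynomial of $\phi$, plus a
suitable small multiple of $|x'|^2$, gives a polynomial $P_0$ with
$\det P_0''\not\equiv0$ and $|P_0-\phi|\le\La^{-2}$ on $\supp\chi$. Its degree
and coefficients are bounded in terms of $D$ and $\ve$.

Fix a smooth non-decreasing function $\Theta$ which equals $0$ on $(-\infty,0]$
and $1$ on $[1,\infty)$. The function $\chi\one_D$ lies between the two
functions
$$f(x)=\chi(x)\,\Theta\big(\La^2(P(x')-x_n)\big),\qquad P=P_0\pm2\La^{-2},$$
whose integrals differ by $O(\La^{-2})$. Up to an error $O(\La^{n-2})$, it
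therefore suffices to estimate $\mathcal E(f)$.

We apply Proposition \ref{cap} to $P$. Let $\zeta_0\in C_0^\infty(-2,2)$ equal
$1$ on $[-1,1]$, and put $\zeta_k(y):=\zeta_0(2^{-k}y)-\zeta_0(2^{1-k}y)$ for
$k\ge1$. Then $f=\sum_{i,k}f_{ik}$, where
$$f_{ik}(x):=f(x)\,\om_i(x')\,\zeta_k\big(r_i^{-2}(P(x')-x_n)\big).$$
For each $i$, only the $O(\log\La)$ values of $k$ with $2^kr_i^2\lesssim\de$
occur. Put
$$
\Phi_{ik}(z):=\big(x_i+T_iz',\ P(x_i)+\nabla P(x_i)\cdot T_iz'+2^kr_i^2z_n\big).
$$
Its linear part has norm $O(\de)$, so $\chi\circ\Phi_{ik}$ has bounded
derivatives. The inverse of the linear part has norm $O(\La^2)$. In the
variables $z$,
$$r_i^{-2}(P(x')-x_n)=P_i(z')-2^kz_n .$$

If $k\ge1$, the factor $\Theta$ is locally constant on the support of the factor
$\zeta_k$, because $\La r_i\ge1$. So $f_{ik}\circ\Phi_{ik}$ is a bump, by
Proposition \ref{cap}(i). The same is true if $k=0$ and $r_i\lesssim\La^{-1}$.
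In the remaining case we write
$\Theta(y)=\int_0^1\one_{\{y>s\}}\Theta'(s)\,ds$. By Proposition \ref{cap}(ii),
this exhibits $f_{i0}\circ\Phi_{i0}$ as an average of patches, with
$F=z_n-P_i(z')+s(\La r_i)^{-2}$.

Lemma \ref{one}, Proposition \ref{cap}(iii) and the inequality $a>n-2$ now give
$$
\mathcal E(f)\lesssim\de^{-1}\La^{n-2}\log^2\La+\La^a\sum_i(|U_i|r_i^2)^{a/n}
\lesssim\de^{-1}\La^a\log^2\La .
$$
Summing over $\chi$, we obtain $\mathcal E(\one_D)\lesssim\La^{a+(n+2)\ve}$.
Consequently
$$\sum_{\La=2^l}\La^{-a-(n+3)\ve}\sup_{\La\le\la\le2\La}\Delta^*_{\rho D}(\la)$$
is finite for almost every $\rho$. It remains to let $\ve$ run through a null
sequence. \QED

\section{Uniform estimates for patches with non-vanishing curvature}\label{nondeg}

Theorem \ref{ae} follows from Theorem \ref{transfer} and the next proposition.
For $n\ge3$ the argument is that of W.~M\"uller \cite{Mu}. We include it because
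we need uniformity, cut-off functions, and principal curvatures of both signs.

\begin{prop}\label{adm}
Every $a>a_n$ is admissible.
\end{prop}

\pf Writing $\chi$ as a linear combination of $O(1)$ bumps, we may assume that
$\chi\ge0$ has small support. For $n=2$ the claim then follows from
\eqref{psisum}, partial summation and Huxley's planar exponent.

Let $n\ge3$, $M_0:=\la^{n-1-a_n}$ and $s_0:=(\la M_0)^{-1}$. The patch lies
between $\chi\Theta(-F/s_0)$ and $\chi\Theta(1-F/s_0)$. Passing to these
functions costs $O(\la^{n-1}/M_0)$. In their Poisson series, the frequencies
$|m|\ge M_0\la^\ve$ contribute $O(1)$ if $N$ is large in terms of $\ve$.

Both functions are averages of the functions $\chi\one_{\{F<s\}}$ with
$|s|\le s_0$. By stationary phase \cite[\S7.7]{Ho}, the Fourier transform of each
of these is, up to $O(|\xi|^{-n-1})$, a sum of two terms $p(\xi)e(H(\xi))$. Here
$p$ is a symbol of order $-(n+1)/2$ supported in a narrow cone. The phase $H$ is
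homogeneous of degree one, and its Hessian is non-degenerate on $\xi^\perp$. All
bounds are uniform, for as many derivatives as we wish if $N$ is large. We have
thus to estimate
\begin{equation}\label{dyadic}
\frac{\la^{n-1}}{M_0}+\la^{\frac{n-1}2}\sum_{M}M^{-\frac{n+1}2}|S_M|,
\end{equation}
where $M\lesssim M_0\la^\ve$ is dyadic and
$$S_M=\sum_{m\in\ZZ^n}b(m/M)\,e(\la H(m)+t\cdot m).$$
We may assume that $b$ is a bump supported in a small ball about a point $\xi_0$
with $|\xi_0|\sim1$.

Let $q=2$ if $n=3,4$, and $q=1$ if $n\ge5$. We claim that there is a vector
$v\in\ZZ^n$ with $|v|\lesssim1$ such that the Hessian determinant of $\pa_v^qH$
at $\xi_0$ has absolute value $\gtrsim1$. Let $K$ be the Hessian of $H$ at
$\xi_0$, restricted to $\xi_0^\perp$, and let $u\in\xi_0^\perp$ be a unit
eigenvector of $K$. First take $v=\xi_0+\sigma u$. Euler's relation at $\xi_0$
reads $H^{(k+1)}(\xi_0,\cdot)=(1-k)H^{(k)}$. It shows that, in a basis consisting
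of an orthonormal basis of $\xi_0^\perp$ and of $\xi_0$, the Hessian of
$\pa_v^qH$ is
$$
\begin{pmatrix}-K+O(\sigma)&-\sigma Ku\\ *&0\end{pmatrix}
\quad\mbox{or}\quad
\begin{pmatrix}2K+O(\sigma)&4\sigma Ku+O(\sigma^2)\\ *&2\sigma^2\langle Ku,u\rangle\end{pmatrix}
$$
for $q=1$ or $q=2$, respectively. The Schur complements of the upper left blocks
are $\sigma^2\langle Ku,u\rangle$ and $-6\sigma^2\langle Ku,u\rangle$, up to
$O(\sigma^3)$. Fixing a small $\sigma$ and approximating the direction of $v$ by
a rational one proves the claim.

If $G$ has bounded derivatives and non-degenerate Hessian near the small support
of a bump $\tilde b$, then Poisson summation and stationary phase give
\begin{equation}\label{B}
\Big|\sum_m\tilde b(m/M)e(TG(m/M))\Big|\lesssim T^{n/2}+M^nT^{-n/2},\qquad T\ge1.
\end{equation}
We apply the Weyl--van der Corput inequality to $S_M$, $q$ times in the direction
$v$. The shifts are $k_1\le Y$ and, if $q=2$, $k_2\le Y^2$, where $Y\ge1$ and
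$Y^q/M$ is small. Up to constants, the differenced phases have the form
$TG(m/M)$ with $G$ close to $\pa_v^qH$. Here $T=\la k_1$ or $T=\la k_1k_2/M$,
respectively. Since $M\le\la$ and $n\ge3$, averaging \eqref{B} over the shifts
yields
\begin{align*}
|M^{-n}S_M|^2&\lesssim Y^{-1}+(\la YM^{-2})^{n/2}&&(q=1),\\
|M^{-n}S_M|^4&\lesssim Y^{-2}+(\la Y^3M^{-3})^{n/2}&&(q=2).
\end{align*}

Put $\theta:=n/(2n+4)$ if $q=1$ and $\theta:=n/(6n+8)$ if $q=2$, and choose
$Y:=(M^{q+1}/\la)^{2\theta}$. We obtain
$$|S_M|\lesssim M^n(\la M^{-q-1})^\theta .$$
Indeed, this is trivial if $Y<1$. Otherwise $Y^q/M$ is small for large $\la$,
since $M\le\la$ for $q=1$ and $M\le\la^{2/3}$ for $q=2$. Hence \eqref{dyadic} is
at most a constant times
$$
\la^{n-1}M_0^{-1}+\la^{n\ve}(\la M_0)^{\frac{n-1}2}(\la M_0^{-q-1})^\theta .
$$
The exponent of $\la$ in $M_0$ is $23/43$ for $n=3$, $11/17$ for $n=4$, and
$(n^2-2)/(n^2+n+2)$ for $n\ge5$. In each case both terms are
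$O(\la^{a_n+n\ve})$. \QED

\section{Sharpness, and proofs of the other results of Section \ref{intro}}\label{rest}

\subsection{Proof of Theorem \ref{sharp}}

Write $gD=\rho D+z$, so that $\Delta_{gD}(\la,0)=\Delta_{\rho D}(\la,\la z)$. For
$l\ge2$, let $\mathcal O_l$ be the interior of the set of all $g$ such that
$$|\Delta_{gD}(\la,0)|>\la^{n-1-\ga-2/l}\quad\mbox{for some }\la>l.$$
It suffices to show that each $\mathcal O_l$ is dense.

By the definition of $\ga$, there are $\xi_k\to\infty$ with
$|\widehat{\one_D}(\xi_k)|\ge|\xi_k|^{-1-\ga-1/l}$. We may assume that
$\xi_k/|\xi_k|$ tends to a unit vector $\nu$. The motions $(\rho_0,z_0)$ for
which $\rho_0\nu=m/|m|$ with some $m\in\ZZ^n\setminus\{0\}$ are dense. Fix one of
them, and choose $\rho_k\to\rho_0$ and $\la_k\to\infty$ with
$\rho_k\xi_k=\la_km$.

The $m$th Fourier coefficient of the periodic function
$t\mapsto\Delta_{\rho_kD}(\la_k,t)$ has absolute value
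$$\la_k^n|\widehat{\one_D}(\xi_k)|\ge c_m\la_k^{n-1-\ga-1/l}.$$
For large $k$, the absolute value of this function therefore exceeds
$\la_k^{n-1-\ga-2/l}$ on a set of positive measure. Pick $t_k$ in this set such
that no lattice point lies on the boundary of $\la_k\rho_kD+t_k$. Then pick
$z_k=z_0+O(1/\la_k)$ with $\la_kz_k\equiv t_k$ modulo $\ZZ^n$. The number of
lattice points in $\la_kgD$ is constant for $g$ near $(\rho_k,z_k)$. Thus
$(\rho_k,z_k)\in\mathcal O_l$, and these motions tend to $(\rho_0,z_0)$. \QED

\subsection{Proof of Corollaries \ref{exact} and \ref{three}}

Theorem \ref{main} gives $\alpha(gD)\le n-1-\min\{\ga,1-\ka\}$ for every motion
$g$ and every planar exponent $\ka$. Corollary \ref{exact} follows from this and
Theorem \ref{sharp}.

Let $d\sigma$ be surface measure and $\nu$ the outer unit normal on $S$, extended
smoothly to $\RR^n$. For smooth $b$ we have
$$
\nabla\one_D=-\nu\,d\sigma,\qquad b\,d\sigma=-\sum_jb\,\nu_j\,\pa_j\one_D.
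$$
Hence \eqref{decay} holds if and only if
$\widehat{b\,d\sigma}(\xi)=O(|\xi|^{-\beta})$ for all smooth $b$.

Now let $S\subset\RR^3$ be of finite type and $x\in S$. Consider the exponents
$\beta$ for which this decay holds for all $b$ supported in some neighborhood of
$x$. By \cite{IKM}, \cite{IM}, their supremum is $1/h(x,S)$. A partition of unity
gives $\ga(D)=1/h(S)$, and Corollary \ref{three} follows. \QED

\subsection{Proof of Proposition \ref{circle}}

For $l=1,2$, close the cylinder $\{x_1^2+x_2^2<1,\ 0\le x_3<l\}$ by two caps of
revolution, so as to obtain a smooth convex body $D_l$. We use the same caps for
both values of $l$, and take them to be spherical near the poles. At least one
principal curvature is non-zero at every boundary point, so $\ga(D_l)\ge1/2$ by
van der Corput's lemma.

If $\la$ is an integer, the upper caps of $\la D_1$ and $\la D_2$ differ by a
lattice translation. For $t=(t',0)$, the difference
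$\Delta_{D_2}(\la,t)-\Delta_{D_1}(\la,t)$ is therefore exactly $\la$ times the
discrepancy of the disc of radius $\la$ centred at $t'$. \QED

\begin{thebibliography}{99}

\bibitem{BCGGT} L.~Brandolini, L.~Colzani, B.~Gariboldi, G.~Gigante and
G.~Travaglini, Discrepancy for convex bodies with isolated flat points,
{\it Rev. Mat. Iberoam.} 36 (2020).

\bibitem{Ca} J.~W.~S.~Cassels, {\it An Introduction to the Geometry of
Numbers}, Springer, 1959.

\bibitem{CdV} Y.~Colin de Verdi\`ere, Nombre de points entiers dans une famille
homoth\'etique de domaines de $\RR^n$, {\it Ann. Sci. \'Ecole Norm. Sup.} 10
(1977).

\bibitem{vdD} L.~van den Dries, {\it Tame Topology and O-minimal Structures},
Cambridge University Press, 1998.

\bibitem{Gr} M.~Greenblatt, Fourier transforms of indicator functions, lattice
point discrepancy, and the stability of integrals, {\it Math. Ann.} 380 (2021).

\bibitem{G1} J.~Guo, On lattice points in large convex bodies, {\it Acta
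Arith.} 151 (2012).

\bibitem{G2} J.~Guo, Lattice points in rotated convex domains, {\it Rev. Mat.
Iberoam.} 31 (2015).

\bibitem{He} C.~S.~Herz, On the number of lattice points in a convex set,
{\it Amer. J. Math.} 84 (1962).

\bibitem{Hl} E.~Hlawka, \"Uber Integrale auf konvexen K\"orpern I,
{\it Monatsh. Math.} 54 (1950).

\bibitem{Ho} L.~H\"ormander, {\it The Analysis of Linear Partial Differential
Operators I}, 2nd ed., Springer, 1990.

\bibitem{Hu} M.~N.~Huxley, Exponential sums and lattice points III, {\it Proc.
London Math. Soc.} 87 (2003).

\bibitem{IKM} I.~A.~Ikromov, M.~Kempe and D.~M\"uller, Sharp $L^p$-estimates
for maximal operators associated to hypersurfaces in $\RR^3$ for $p>2$, arXiv
preprint, 2007; see also {\it Acta Math.} 204 (2010).

\bibitem{IM} I.~A.~Ikromov and D.~M\"uller, Uniform estimates for the Fourier
transform of surface carried measures in $\RR^3$ and an application to Fourier
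restriction, {\it J. Fourier Anal. Appl.} 17 (2011).

\bibitem{IT} I.~A.~Ikromov and G.~Toshpulatov, Sharp estimates for the Fourier
transform of surface-carried measures and maximal operators associated with
hypersurfaces in $\RR^4$ with vanishing Gaussian curvature, arXiv:2602.18163.

\bibitem{ISS} A.~Iosevich, E.~Sawyer and A.~Seeger, Two problems associated
with convex finite type domains, {\it Publ. Mat.} 46 (2002).

\bibitem{IKKN} A.~Ivi\'c, E.~Kr\"atzel, M.~K\"uhleitner and W.~G.~Nowak,
Lattice points in large regions and related arithmetic functions: recent
developments in a very classic topic, in {\it Elementare und analytische
Zahlentheorie}, Franz Steiner, 2006.

\bibitem{Kr} E.~Kr\"atzel, {\it Lattice Points}, Kluwer, 1988.

\bibitem{Mu} W.~M\"uller, Lattice points in large convex bodies, {\it Monatsh.
Math.} 128 (1999).

\bibitem{MN} W.~M\"uller and W.~G.~Nowak, Lattice points in planar domains:
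applications of Huxley's ``discrete Hardy--Littlewood method'', in Lecture
Notes in Math. 1452, Springer, 1990.

\bibitem{NN} Yu.~Nesterov and A.~Nemirovskii, {\it Interior-Point Polynomial
Algorithms in Convex Programming}, SIAM, 1994.

\bibitem{Oh} S.~Oh, Maximal estimates for averages over degenerate
hypersurfaces, arXiv preprint.

\bibitem{Pe} M.~Peter, Lattice points in convex bodies with planar points on
the boundary, {\it Monatsh. Math.} 135 (2002).

\bibitem{R1} B.~Randol, A lattice-point problem I, II, {\it Trans. Amer. Math.
Soc.} 121 and 125 (1966).

\bibitem{R2} B.~Randol, On the asymptotic behavior of the Fourier transform of
the indicator function of a convex set, {\it Trans. Amer. Math. Soc.} 139
(1969).

\bibitem{Sk} M.~M.~Skriganov, Ergodic theory on $SL(n)$, Diophantine
approximations and anomalies in the lattice point problem, {\it Invent. Math.}
132 (1998).

\bibitem{V} A.~N.~Varchenko, Number of lattice points in families of homothetic
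domains in $\RR^n$, {\it Funct. Anal. Appl.} 17 (1983).

\bibitem{YC} Y.~Yomdin and G.~Comte, {\it Tame Geometry with Application in
Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
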